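\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[hmargin=32mm,vmargin=36mm]{geometry}

\numberwithin{equation}{section}

\newtheorem{lem}{Lemma}[section]
\newtheorem{tw}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{twa}{Theorem A}
\newtheorem*{twb}{Theorem B}
\newtheorem*{twc}{Theorem C}
\newtheorem*{twd}{Theorem D}

\theoremstyle{definition}
\newtheorem{de}[lem]{Definition}
\newtheorem{convent}[lem]{Convention}

\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\topv}{\operatorname{top}}
\newcommand{\lev}{\operatorname{lev}}

\begin{document}

\title{Rapid decay for systolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every systolic group has the rapid decay property. More generally, this holds for any group acting with uniformly bounded stabilisers on a uniformly locally finite systolic complex, of arbitrary dimension. In particular, all groups with a finite classical or graphical $C(6)$ presentation have rapid decay. The geometric part of the proof shows that geodesics with a common endpoint are arranged in a tree-like way, as are the axes of a hyperbolic isometry. The analytic part is a criterion for rapid decay, proved by assigning origins to the trajectories of a Markov chain. The criterion applies also to $\mathrm{CAT}(0)$ groups of finite Assouad--Nagata dimension.
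\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $G$ be a countable group with a length function $\ell$. For $\varphi\in\mathbb{C}G$ let $\|\varphi\|_*$ be the norm of the operator of convolution by $\varphi$ on $\ell^2(G)$. The group $G$ has the \emph{rapid decay property} (RD) with respect to $\ell$ if there is a polynomial $P$ such that
\[
\|\varphi\|_*\leqslant P(r)\,\|\varphi\|_2
\]
whenever $\varphi$ is supported on elements of length at most $r$. A finitely generated group is said to have RD if this holds for a word length. The inequality was discovered by Haagerup \cite{Haa} for free groups, and its general study goes back to Jolissaint \cite{Jol}. It enters the proof of the Novikov conjecture for hyperbolic groups \cite{CM} and Lafforgue's work on the Baum--Connes conjecture \cite{Laf02}.

Groups known to have RD include hyperbolic groups \cite{Jol,dlH}, groups hyperbolic relative to subgroups with RD \cite{DS}, cocompactly cubulated groups \cite{CR} and mapping class groups \cite{BM}; see the surveys \cite{Cha,Sap}. The usual proofs analyse triangles. One shows that every triangle has a centre which is nearly determined by each of its sides, or else one reduces to a family of triangles rigid enough for a direct computation, as was done for $\widetilde A_2$--buildings by Ramagge, Robertson and Steger \cite{RRS}. Non-positive curvature by itself does not supply either kind of information.

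In this article we establish RD for groups of simplicial non-positive curvature.\medskip

A \emph{systolic complex} is a simply connected flag simplicial complex without induced cycles of length $4$ or $5$. A \emph{systolic group} is a group acting properly and cocompactly on one. These complexes appear in the work of Chepoi \cite{Che00}, Januszkiewicz--\'Swi\k{a}tkowski \cite{JS} and Haglund \cite{Hag}. They may have any dimension, and they may contain flats which branch in many ways.

Apart from the classes listed above, RD was known for groups acting on $\widetilde A_2$--buildings \cite{RRS} (see also \cite{BN}), and for some Artin groups of large type \cite{CHR}. The closest earlier result is due to Barr\'e and Pichot \cite{BP}. They treat $\mathrm{CAT}(0)$ complexes built of equilateral triangles, that is, systolic complexes of dimension two. We remove the restriction on the dimension.

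\begin{twa}[Theorem~\ref{mainthm}]
Let $G$ act on a uniformly locally finite systolic complex, with vertex stabilisers of uniformly bounded order. Then for any vertex $v$ the group $G$ has RD with respect to the length $g\mapsto d(v,gv)$. In particular, every systolic group has RD.
\end{twa}

The bound on stabilisers cannot be replaced by properness of the action; see Section~\ref{sec:sharp}. Osajda and Prytu{\l}a \cite{OPry}, extending a result of Wise, showed that graphical $C(6)$ groups are systolic. Such groups need not be hyperbolic, and we obtain the following.

\begin{twb}[Corollary~\ref{cor:c6}]
A group acting properly and cocompactly on a simply connected $C(6)$ graphical complex has RD. In particular, every group with a finite classical or graphical $C(6)$ presentation has RD.
\end{twb}

Our approach has parallels with the description of the minimal displacement set of a hyperbolic isometry in \cite{OPry}. That description has two parts. The axes of the isometry form a graph with the bottleneck property, hence a quasi-tree. A coherent choice of an origin on every axis then splits the minimal displacement set, coarsely, as the product of this graph and a line. Our proof also has two parts, in which no isometry is present, and the first takes a cue from this quasi-tree.

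In the first part, axes are replaced by geodesics ending at a fixed vertex. They satisfy a bottleneck property with linear bounds (Lemma~\ref{lem:bottleneck}). From this we deduce that a uniformly locally finite systolic complex \emph{admits linear roundings}: for every $s$ there is a random map which moves vertices by $O(s)$, and which collapses any given ball of radius $s$ with a definite probability.

In the second part, we assign origins to trajectories of a Markov chain associated with a convolution operator. The origin of a trajectory is an iterated midpoint of some of its points. It is defined using a \emph{coarse mean}, which is an equivariant map of two variables that is coarsely $\frac12$--Lipschitz in each of them. In a systolic complex such a map comes from the Euclidean geodesics of Osajda and Przytycki \cite{OPrz}. The outcome is the following criterion.

\begin{twc}[Theorem~\ref{thm:criterion} and Lemma~\ref{lem:kernelsRD}]
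Let $G$ act freely by isometries on a pseudometric space $V$ of bounded geometry. If $V$ has a coarse mean and admits linear roundings, then $G$ has RD with respect to the length $g\mapsto d(x,gx)$, for any $x\in V$.
\end{twc}

To prove Theorem C we show that a definite part of the norm of a bounded power of the operator is carried by trajectories whose origins lie in one small ball. Recording a trajectory by its origin, and by its position relative to the origin, turns this part into an operator of half the original propagation. Hence the best constant in the RD inequality grows by a bounded factor when $r$ is doubled. No classification of triangles is needed, and the argument applies outside the systolic setting.

\begin{twd}[Corollary~\ref{cor:cat0}]
Every $\mathrm{CAT}(0)$ group of finite Assouad--Nagata dimension has RD.
\end{twd}

We do not know whether the assumption on the dimension can be removed from Theorem D. Our proofs give no useful estimate for the degree of the polynomial $P$.\medskip

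\noindent
\textbf{Organisation.} Section~\ref{sec:prelim} reformulates RD in terms of invariant kernels, defines means and roundings, and states the facts about systolic complexes that we quote. In Section~\ref{sec:tree} we prove the bottleneck property and construct the roundings. Section~\ref{sec:traj}, which does not depend on Section~\ref{sec:tree}, contains the proof of the criterion. Theorems A and D are deduced in Section~\ref{sec:main}. Section~\ref{sec:ex} gives examples, including Theorem B.

\section{Preliminaries}\label{sec:prelim}

\subsection{Rapid decay and invariant kernels}\label{sec:kernels}

As in \cite{RRS,Laf00}, it is convenient to work with kernels on a space on which the group acts freely.

\begin{convent}\label{conv:V}
By $(V,d)$ we denote a non-empty pseudometric space on which a group $G$ acts freely by isometries. Balls $B(x,r)$ are closed. We assume that $V$ has \emph{bounded geometry}, that is, $\sup_x|B(x,r)|<\infty$ for every $r$. In particular $V$ is countable. We fix a set $D\subset V$ of representatives of the orbits.
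\end{convent}

For a matrix $T\colon V\times V\to[0,\infty)$ we write $\|T\|$ for its operator norm on $\ell^2(V)$. This is the supremum of $\sum_{x,y}\xi(x)T(x,y)\zeta(y)$ over non-negative unit vectors $\xi,\zeta$. In particular it is monotone in the entries of $T$.

A \emph{kernel of propagation at most $r$} is a $G$--invariant matrix $f\colon V\times V\to[0,\infty)$ such that $f(x,y)=0$ for $d(x,y)>r$, and such that
\[
\|f\|_2^2=\sum_{(x,y)\in G\backslash V^2}f(x,y)^2=\sum_{y\in D}\ \sum_{x\in V}f(x,y)^2
\]
is finite. The second expression is a sum of squared norms of columns. Therefore the matrix powers of $f$ satisfy
\begin{equation}\label{eq:powers}
\|f^k\|_2\leqslant\|f\|^{k-1}\|f\|_2\qquad(k\geqslant1).
\end{equation}
Let $K(r)$ be the least constant such that $\|f\|\leqslant K(r)\|f\|_2$ for all kernels of propagation at most $r$. The function $K$ is non-decreasing. The entries of $f$ are bounded by $\|f\|_2$, so the Schur test gives
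\begin{equation}\label{eq:Kfinite}
K(r)\leqslant\sup_x|B(x,r)|<\infty.
\end{equation}

\begin{lem}\label{lem:kernelsRD}
If $K$ is bounded by a polynomial, then for every $x\in V$ the group $G$ has RD with respect to $\ell(g)=d(x,gx)$. If in addition $G$ is finitely generated, then $G$ has RD.
\end{lem}

\begin{proof}
Let $\varphi\in\mathbb CG$ be supported on elements with $\ell\leqslant r$. Put $f(gx,hx)=|\varphi(g^{-1}h)|$, and let $f$ vanish outside $Gx\times Gx$. This is a kernel of propagation at most $r$ with $\|f\|_2=\|\varphi\|_2$. After inverting both indices it becomes the matrix of left convolution by $|\varphi|$. Thus $\|\varphi\|_*\leqslant\|f\|\leqslant K(r)\|\varphi\|_2$. The last assertion holds because $\ell$ is bounded by a multiple of any word length.
\end{proof}

\subsection{Means and roundings}

\begin{de}\label{def:mean}
A \emph{coarse mean} on $V$ is a $G$--equivariant map $\mu\colon V\times V\to V$ for which there is $C\geqslant0$ such that, for all $x,y,x',y'\in V$,
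\[
d\big(\mu(x,y),\mu(x',y')\big)\leqslant\tfrac12d(x,x')+\tfrac12d(y,y')+C.
\]
\end{de}

Given $\mu$, define equivariant maps $\mu_j\colon V^{2^j}\to V$ by $\mu_0=\mathrm{id}$ and $\mu_{j+1}(\mathbf x,\mathbf y)=\mu(\mu_j(\mathbf x),\mu_j(\mathbf y))$. By induction on $j$ we have
\begin{equation}\label{eq:iterated}
d\big(\mu_j(\mathbf x),\mu_j(\mathbf x')\big)\leqslant2^{-j}\sum_{i=1}^{2^j}d(x_i,x_i')+jC.
\end{equation}

\begin{de}\label{def:rounding}
Let $A\geqslant1$ and $0<\delta\leqslant1$. An \emph{$(A,\delta)$--rounding at scale $s$} is a random map $\pi\colon V\to V$ such that for every $x\in V$ we have $d(x,\pi(x))\leqslant As$ and
\[
\Prob\big(\pi\text{ is constant on }B(x,s)\big)\geqslant\delta.
\]
The space $V$ \emph{admits linear roundings} if for some $A$ and $\delta$ it has an $(A,\delta)$--rounding at every scale $s\geqslant1$.
\end{de}

The group plays no role in Definition~\ref{def:rounding}. The fibres of a rounding form what is usually called a padded random partition; see for instance \cite{LN}.

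\subsection{Systolic complexes}\label{sec:systolic}

Let $X$ be a systolic complex. Thus $X$ is connected, simply connected and flag, and each of its embedded cycles of length $4$ or $5$ has a diagonal. We use the edge-path metric $d$ on the vertex set $X^{(0)}$, and all actions are simplicial. The complex is \emph{uniformly locally finite} if the degrees of its vertices are bounded. We write $u\simeq v$ if the vertices $u,v$ are equal or adjacent. A \emph{path of length $m$} is a sequence $v_0\simeq v_1\simeq\dots\simeq v_m$.

We quote two results. The first one is a special case of the Projection Lemma.

\begin{lem}[{\cite[Corollary 7.5 and Lemma 7.7]{JS}}]\label{lem:projection}
Let $S_n$ be the set of vertices at distance $n$ from a fixed vertex of $X$. For $n\geqslant1$ the following hold:
\begin{enumerate}[label=(\roman*)]
\item\label{proj1} the neighbours in $S_{n-1}$ of a vertex of $S_n$ are pairwise adjacent,
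\item\label{proj2} two adjacent vertices of $S_n$ have a common neighbour in $S_{n-1}$.
\end{enumerate}
\end{lem}

To vertices $x,y$ at distance $n$, Osajda and Przytycki associate a sequence of simplices $\tau_0=x,\tau_1,\dots,\tau_n=y$, the \emph{Euclidean geodesic} from $x$ to $y$ \cite[Section 9]{OPrz}. The construction is canonical and treats the two ends in the same way. So it commutes with automorphisms of $X$, and the Euclidean geodesic from $y$ to $x$ is the reversed sequence. Each vertex of each $\tau_k$ lies on a geodesic $(v_0,\dots,v_n)$ with $v_i\in\tau_i$ for all $i$ \cite[Remark 3.1]{OPrz}. Put $\tau(x,y)=\tau_{\lfloor n/2\rfloor}$. The second result is the case $c=\frac12$ of their convexity theorem.

\begin{tw}[{\cite[Theorem C]{OPrz}}]\label{thm:euclid}
There is a universal constant $C_0$ such that for all vertices $x,y,y'$ of a systolic complex, and all vertices $p\in\tau(x,y)$ and $p'\in\tau(x,y')$, we have $d(p,p')\leqslant\frac12d(y,y')+C_0$.
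\end{tw}

\section{Tree-like structure of geodesics with a common endpoint}\label{sec:tree}

Throughout this section $X$ is a systolic complex whose vertices have degree at most $\Delta$. Our aim is the following.

\begin{prop}\label{prop:rounding}
There is $A=A(\Delta)$ such that $X^{(0)}$ has an $(A,\frac12)$--rounding at every scale $s\geqslant1$.
\end{prop}

We attach to every vertex a nested family of sets which depends on the vertex in a controlled way. This scheme is familiar from work on Property A and asymptotic dimension \cite{SW,ANWZ}. For systolic complexes it was carried out in dimension two in \cite{HoO}, and under conditions on intervals in \cite{BCGOa,BCGOb}. Here the bottleneck property shows, with no further assumptions, that our sets are paths of linear size.

\subsection{The bottleneck property}

Fix a vertex $o$. Write $|v|=d(o,v)$ and $S_n=\{v:|v|=n\}$. We define a linear order $\preceq$ on each $S_n$, and maps $F\colon S_n\to S_{n-1}$, by breadth-first search. Suppose that $S_{n-1}$ has been ordered. For $v\in S_n$ let $F(v)$ be the least neighbour of $v$ in $S_{n-1}$. Then order the finite set $S_n$ in any way such that
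\begin{equation}\label{eq:monotone}
u\preceq v\ \Longrightarrow\ F(u)\preceq F(v).
\end{equation}
Put also $F(o)=o$. The orbits of $F$ run along geodesics to $o$, and they take the place of the axes in \cite{OPry}. The next lemma is due to Chepoi \cite{Che97}. We include the short proof.

\begin{lem}\label{lem:chepoi}
Let $n\geqslant1$ and let $u,v\in S_n$ satisfy $u\simeq v$ and $u\preceq v$. Then $u$ is adjacent to $F(v)$.
\end{lem}

\begin{proof}
We use induction on $n$. The cases $n=1$ and $u=v$ are clear. Otherwise let $w\in S_{n-1}$ be a common neighbour of $u$ and $v$. We have $F(u)\preceq F(v)\preceq w$, and if either inequality is an equality then we are done.

Assume that both are strict. By Lemma~\ref{lem:projection}.\ref{proj1} the vertices $F(u)$ and $F(v)$ are adjacent to $w$. By induction they are adjacent to $F(w)$. Hence $(u,v,F(v),F(w),F(u))$ is an embedded cycle of length $5$. The vertex $F(w)\in S_{n-2}$ is adjacent to neither $u$ nor $v$. The vertex $v$ is not adjacent to $F(u)$, since $F(u)\prec F(v)$. So a diagonal joins $u$ to $F(v)$, or $F(u)$ to $F(v)$. In the second case the cycle $(u,v,F(v),F(u))$ has a diagonal, which has to join $u$ to $F(v)$.
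\end{proof}

Combining Lemma~\ref{lem:chepoi} with Lemma~\ref{lem:projection}.\ref{proj1}, we get for $u,v,w\in S_n$:
\begin{equation}\label{eq:valley}
\text{if }u\simeq v\simeq w,\ v\preceq u\text{ and }v\preceq w,\text{ then }F(u)\simeq F(w).
\end{equation}
For $n=0$ this is trivial. Taking $w=v$, we see that $F$ preserves the relation $\simeq$ on each sphere.

For an integer $l$, possibly negative, and a vertex with $|v|\geqslant l$, put $P_l(v)=F^{|v|-l}(v)$. This vertex lies in $S_{\max\{l,0\}}$. We have
\begin{equation}\label{eq:simplicial}
u\simeq v\text{ and }|u|,|v|\geqslant l\ \Longrightarrow\ P_l(u)\simeq P_l(v).
\end{equation}
For $|u|=|v|$ this was just observed. If $|u|=|v|-1$, then $u\simeq F(v)$ by Lemma~\ref{lem:projection}.\ref{proj1}, and the previous case applies.

\begin{lem}[Bottleneck Lemma]\label{lem:bottleneck}
Let $(v_0,\dots,v_m)$ be a path in $S_n$ such that $v_i\preceq v_0$ and $v_i\preceq v_m$ for $0<i<m$. Then $F^j(v_0)\simeq F^j(v_m)$ for all $j\geqslant m$.
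\end{lem}

\begin{proof}
We use induction on $m$, for all $n$ at once. For $m\leqslant1$ the claim holds because $F$ preserves $\simeq$. For $m\geqslant2$ choose $0<i<m$ with $v_i$ least. By \eqref{eq:valley} we have $F(v_{i-1})\simeq F(v_{i+1})$. Apply $F$ to the path and delete the $i$--th term. The result is a path of length $m-1$ from $F(v_0)$ to $F(v_m)$, and by \eqref{eq:monotone} it satisfies the assumption of the lemma.
\end{proof}

\subsection{Paths of records}

Fix an integer $L\geqslant1$ and let $x\in S_n$. Denote by $\topv_a(x)$ the greatest vertex which can be joined to $x$ by a path in $S_n$ of length at most $a$. Call $v\in S_n$ an \emph{$a$--record} of $x$ if there is a path in $S_n$ from $x$ to $v$, of length at most $a$, all of whose vertices are $\preceq v$. For integers $0\leqslant k\leqslant L$ define
\begin{align*}
R(x,k)&=\{v: v\text{ is an $(L+k)$--record of $x$ and }v\succeq\topv_{L-k}(x)\},\\
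Z(x,k)&=F^{4L}\big(R(x,k)\big).
\end{align*}
These sets are non-empty, since $\topv_L(x)\in R(x,k)$. Moreover $Z(x,k)\subset B(x,6L)$.

\begin{lem}\label{lem:records}
The sets $Z(x,k)$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{rec1} If $x$ and $y$ are joined by a path in $S_n$ of length at most $e$, and $k+e\leqslant L$, then $Z(y,k)\subset Z(x,k+e)$. In particular $Z(x,k)$ increases with $k$.
\item\label{rec2} $|Z(x,k)|\leqslant3(\Delta+1)L$.
\item\label{rec3} $\diam Z(x,k)\leqslant|Z(x,k)|$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $v\in R(y,k)$. Then $v\succeq\topv_{L-k}(y)\succeq\topv_{L-k-e}(x)$. Since $e\leqslant L-k$, every vertex of the given path from $x$ to $y$ is $\preceq\topv_{L-k}(y)\preceq v$. Concatenating this path with one which exhibits $v$ as an $(L+k)$--record of $y$, we see that $v$ is an $(L+k+e)$--record of $x$. Thus $R(y,k)\subset R(x,k+e)$.

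(ii) Fix a path $\gamma$ in $S_n$ of length at most $2L$ from $x$ to $\topv_{2L}(x)$. Let $v\in R(x,k)$. As $v\preceq\topv_{2L}(x)$, there is a first vertex $u$ of $\gamma$ with $u\succeq v$. Go from $v$ back to $x$ along a path which exhibits $v$ as a record, and then follow $\gamma$ to $u$. This path has length at most $4L$, and its interior vertices are $\preceq v\preceq u$. By Lemma~\ref{lem:bottleneck} we get $F^{4L}(v)\simeq F^{4L}(u)$. Hence $Z(x,k)$ lies in the $1$--neighbourhood of the set $F^{4L}(\gamma)$, which has at most $2L+1\leqslant3L$ elements.

(iii) Let $v\prec w$ be consecutive elements of $R(x,k)$. Take a path which exhibits $w$ as an $(L+k)$--record of $x$, and let $u$ be its first vertex with $u\succ v$. Then $u$ is an $(L+k)$--record of $x$ as well, so $u\in R(x,k)$. Since $v\prec u\preceq w$, we have $u=w$. As in (ii) we obtain a path from $v$ through $x$ to $w$, of length at most $4L$, whose interior vertices are $\preceq v$. Therefore $F^{4L}(v)\simeq F^{4L}(w)$. It follows that $Z(x,k)$ spans a connected subgraph of $X$, which gives the claim.
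\end{proof}

\subsection{Construction of the roundings}

We select a vertex of $Z(x,k)$ by taking the one with the least random label, as in min-wise hashing \cite{Bro}. One selection need not collapse a ball with the required probability. However, it shrinks small sets on average, and so it can be repeated at decreasing scales.

\begin{lem}\label{lem:stage}
There is $c=c(\Delta)$ with the following property. For every integer $L\geqslant1$ there is a random map $\sigma\colon X^{(0)}\to X^{(0)}$ which moves each vertex by at most $8L$, and such that every non-empty set $B\subset X^{(0)}$ of diameter $e\leqslant L$ satisfies
\[
\Ex\sqrt{\diam\sigma(B)}\leqslant\frac{c\,e}{\sqrt L}.
\]
\end{lem}

\begin{proof}
Choose $a$ and $k$ uniformly in $\{1,\dots,L\}$, and give every vertex a label chosen uniformly in $[0,1]$. All the choices are independent. Almost surely the labels are distinct. For a vertex $v$ let $\lev(v)$ be the greatest integer which is at most $|v|$ and is congruent to $a$ modulo $L$. Put $\hat v=P_{\lev(v)-L}(v)$, and let $\sigma(v)$ be the vertex of $Z(\hat v,k)$ with the least label. Then $d(v,\hat v)\leqslant2L$, and so $d(v,\sigma(v))\leqslant8L$.

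We may assume that $e\geqslant1$. Call the pair $(a,k)$ \emph{good} if $\lev$ is constant on $B$ and $e\leqslant k\leqslant L-e$. The first condition depends only on $a$, and it fails with probability at most $e/L$. The second fails with probability at most $2e/L$. We always have $\diam\sigma(B)\leqslant17L$. Thus the pairs which are not good contribute at most $3\sqrt{17}\,e/\sqrt L$ to the expectation.

Fix $a$ such that $\lev$ takes a single value $l$ on $B$. Fix $v\in B$ and put $z_i=|Z(\hat v,i)|$. A geodesic from $v$ to any $u\in B$ has length at most $e\leqslant L$, so all its vertices $w$ satisfy $|w|\geqslant l-L$. By \eqref{eq:simplicial} the vertices $\hat v$ and $\hat u$ are joined within their sphere by a path of length at most $e$. If $(a,k)$ is good, Lemma~\ref{lem:records}.\ref{rec1} gives
\[
Z(\hat v,k-e)\subset Z(\hat u,k)\subset Z(\hat v,k+e)\qquad\text{for all }u\in B.
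\]
With probability $z_{k-e}/z_{k+e}$ the least label in $Z(\hat v,k+e)$ occurs in $Z(\hat v,k-e)$, and then $\sigma$ is constant on $B$. In any case $\diam\sigma(B)\leqslant z_{k+e}$ by Lemma~\ref{lem:records}.\ref{rec3}. Hence, for a good pair,
\[
\Ex\Big(\sqrt{\diam\sigma(B)}\ \Big|\ a,k\Big)\leqslant\frac{z_{k+e}-z_{k-e}}{\sqrt{z_{k+e}}}\leqslant2\big(\sqrt{z_{k+e}}-\sqrt{z_{k-e}}\big).
\]
The sum of the right-hand sides over $e\leqslant k\leqslant L-e$ telescopes, and it is at most $4e\sqrt{z_L}$. Dividing by $L$ and using Lemma~\ref{lem:records}.\ref{rec2}, we see that good pairs contribute at most $4\sqrt{3(\Delta+1)}\,e/\sqrt L$. The lemma follows with $c=3\sqrt{17}+4\sqrt{3(\Delta+1)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rounding}]
Fix an integer $q\geqslant16c^2$. Let $J$ be the least integer with $4^J\geqslant32s$, and put $L_j=q\,4^{J-j}$ for $0\leqslant j\leqslant J$. Let $\sigma_0,\dots,\sigma_J$ be independent random maps given by Lemma~\ref{lem:stage} for $L_0,\dots,L_J$. We show that $\pi=\sigma_J\circ\dots\circ\sigma_0$ is the required rounding. It moves vertices by at most
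\[
8\sum_jL_j\leqslant11q\,4^J\leqslant1408\,qs.
\]

Fix a vertex $x$. For $0\leqslant j\leqslant J+1$ let $e_j$ be the diameter of the image of $B(x,s)$ under $\sigma_{j-1}\circ\dots\circ\sigma_0$; thus $e_0\leqslant2s$. For $0\leqslant j\leqslant J+2$ let $\mathcal E_j$ be the event that $e_i\leqslant4^{J-i}$ for all $i<j$. Put $u_j=\Ex(\sqrt{e_j}\,\mathbf 1_{\mathcal E_j})$.

Let $j\leqslant J$. The event $\mathcal E_{j+1}$ is determined by $\sigma_0,\dots,\sigma_{j-1}$, and on it we have $e_j\leqslant L_j/q$. On this event Lemma~\ref{lem:stage} gives
\[
\Ex\big(\sqrt{e_{j+1}}\ \big|\ \sigma_0,\dots,\sigma_{j-1}\big)\leqslant\frac{c\,e_j}{\sqrt{L_j}}\leqslant\frac{c\sqrt{e_j}}{\sqrt q}\leqslant\frac{\sqrt{e_j}}4.
\]
Since $\mathcal E_{j+1}\subset\mathcal E_j$, we get $u_{j+1}\leqslant u_j/4$. So $u_j\leqslant4^{-j}\sqrt{2s}$ for $0\leqslant j\leqslant J+1$. By Markov's inequality,
\[
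\Prob(\mathcal E_j\setminus\mathcal E_{j+1})\leqslant\frac{u_j}{2^{J-j}}\leqslant2^{-j}\,\frac{\sqrt{2s}}{2^J}\leqslant\frac{2^{-j}}4.
\]
Summing over $j$ gives $\Prob(\mathcal E_{J+2})\geqslant\frac12$. On $\mathcal E_{J+2}$ the integer $e_{J+1}$ is at most $\frac14$, and so $\pi$ is constant on $B(x,s)$.
\end{proof}

\section{Quasi-product structure of the set of trajectories}\label{sec:traj}

This section is devoted to the criterion. Let $G$ and $V$ be as in Convention~\ref{conv:V}, and let $K$ be the function from Section~\ref{sec:kernels}.

\begin{tw}\label{thm:criterion}
Suppose that $V$ has a coarse mean and admits linear roundings. Then there are constants $\Lambda$ and $r_0$ such that
\[
K(r)\leqslant\Lambda\,K(r/2)\qquad\text{for all }r\geqslant r_0.
\]
Consequently, $K$ is bounded by a polynomial.
\end{tw}

Until the end of the section we fix $\mu$ and $C$ as in Definition~\ref{def:mean}, and $A$ and $\delta$ as in Definition~\ref{def:rounding}.

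\begin{de}
Let $f$ be a kernel and let $k\geqslant1$. A \emph{trajectory} from $x$ to $y$ is a sequence $\omega=(\omega_0,\dots,\omega_k)\in V^{k+1}$ with $\omega_0=x$ and $\omega_k=y$. Its \emph{weight} is $w(\omega)=\prod_{i=1}^kf(\omega_{i-1},\omega_i)$. An \emph{origin map} is any $G$--equivariant map $b\colon V^{k+1}\to V$. For $z\in V$ and $t\geqslant1$ define the matrix $T_{b,z,t}$ by
\[
T_{b,z,t}(x,y)=\sum\big\{w(\omega):\omega\text{ is a trajectory from $x$ to $y$ with }b(\omega)\in B(z,t)\big\}.
\]
\end{de}

The total weight of all trajectories from $x$ to $y$ is $f^k(x,y)$. So $T_{b,z,t}\leqslant f^k$ entrywise. We bound the norm of $T_{b,z,t}$ from above for every origin map, and then from below for a suitable one.

\subsection{Splitting along origins}

The point of the next estimate is that the propagation of $f$ does not appear in it.

\begin{prop}\label{prop:upper}
For all $f$, $k$, $b$, $z$ and $t\geqslant1$ we have
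\[
\|T_{b,z,t}\|\leqslant\delta^{-2}K(2At)\,\|f^k\|_2.
\]
\end{prop}

\begin{proof}
Let $\pi$ and $\pi'$ be independent $(A,\delta)$--roundings at scale $t$. For $x\in V$ let $g$ be the unique element of $G$ with $x\in gD$, and put $\pi_x=g\pi g^{-1}$ and $\pi'_x=g\pi'g^{-1}$. These are again $(A,\delta)$--roundings at scale $t$. For $h\in G$ we have $\pi_{hx}=h\pi_xh^{-1}$ and $\pi'_{hx}=h\pi'_xh^{-1}$.

Let $\Phi(x,y,u,v)$ be the total weight of the trajectories $\omega$ from $x$ to $y$ such that
\[
\pi_x(b(\omega))=u\qquad\text{and}\qquad\pi'_y(b(\omega))=v.
\]
For each value of $(\pi,\pi')$ this is a $G$--invariant function on $V^4$, and
\begin{equation}\label{eq:partition}
\sum_{u,v}\Phi(x,y,u,v)=f^k(x,y).
\end{equation}
Put $T'(x,y)=\Phi(x,y,\pi_x(z),\pi'_y(z))$. For given $x$ and $y$, with probability at least $\delta^2$ both $\pi_x$ and $\pi'_y$ are constant on $B(z,t)$. When this happens, every trajectory counted in $T_{b,z,t}(x,y)$ is counted in $T'(x,y)$. Hence $\delta^2T_{b,z,t}\leqslant\Ex T'$ entrywise. It remains to show that $\|T'\|\leqslant K(2At)\|f^k\|_2$ for each value of $(\pi,\pi')$.

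Define
\[
\bar f(u,v)=\Big(\sum_{x,y}\Phi(x,y,u,v)^2\Big)^{1/2}\quad\text{if }d(u,v)\leqslant2At,
\]
and $\bar f(u,v)=0$ otherwise. This matrix is $G$--invariant. Since the action is free, \eqref{eq:partition} gives
\[
\|\bar f\|_2^2\leqslant\sum_{G\backslash V^4}\Phi^2=\sum_{(x,y)\in G\backslash V^2}\ \sum_{u,v}\Phi(x,y,u,v)^2\leqslant\|f^k\|_2^2.
\]
So $\bar f$ is a kernel of propagation at most $2At$, and $\|\bar f\|\leqslant K(2At)\|f^k\|_2$.

Let $\xi,\zeta\in\ell^2(V)$ be non-negative unit vectors. The sets $V_u=\{x:\pi_x(z)=u\}$, for $u\in B(z,At)$, partition $V$. So do the sets $V'_v=\{y:\pi'_y(z)=v\}$, for $v\in B(z,At)$. Let $\bar\xi(u)$ be the norm of the restriction of $\xi$ to $V_u$, and let $\bar\zeta(v)$ be the norm of the restriction of $\zeta$ to $V'_v$. Then $\bar\xi$ and $\bar\zeta$ are unit vectors. The Cauchy--Schwarz inequality on each set $V_u\times V'_v$ yields
\begin{align*}
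\sum_{x,y}\xi(x)T'(x,y)\zeta(y)&=\sum_{u,v\in B(z,At)}\ \sum_{(x,y)\in V_u\times V'_v}\xi(x)\zeta(y)\,\Phi(x,y,u,v)\\
&\leqslant\sum_{u,v\in B(z,At)}\bar\xi(u)\bar\zeta(v)\,\bar f(u,v)\leqslant\|\bar f\|.\qedhere
\end{align*}
\end{proof}

\subsection{Concentration of origins}

We need two lemmas. The first is a form of the operator norm localisation of \cite{CTWY}. For $U\subset V$ we write $f_U$ for the restriction of $f$ to $U\times U$.

\begin{lem}\label{lem:local}
Let $f\neq0$ be a kernel of propagation at most $r$, where $r\geqslant1$. Then there is a finite set $U\subset V$ with $\diam U\leqslant2Ar$ and $\|f_U\|\geqslant\frac\delta2\|f\|$.
\end{lem}

\begin{proof}
Let $\pi$ be an $(A,\delta)$--rounding at scale $r$. Put $f_\pi(x,y)=f(x,y)$ if $\pi(x)=\pi(y)$, and $f_\pi(x,y)=0$ otherwise. Then $\Ex f_\pi\geqslant\delta f$ entrywise, so $\sup_\pi\|f_\pi\|\geqslant\delta\|f\|$. The matrix $f_\pi$ is the direct sum of the matrices $f_U$ over the fibres $U$ of $\pi$, and each fibre lies in a ball of radius $Ar$.
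\end{proof}

The second lemma is a finite version, for Hilbert spaces, of the concentration theorem of Kalton and Randrianarivony \cite{KR}, and the proof follows their method. Let $[M]^n$ be the set of strictly increasing $n$--tuples in $\{1,\dots,M\}$. Two tuples are \emph{neighbours} if they differ in exactly one coordinate. We write $I<I'$ if all entries of $I$ are smaller than all entries of $I'$.

\begin{lem}\label{lem:hamming}
For every $n\geqslant1$ there is $M\geqslant n$ with the following property. Let $\varepsilon>0$, and let $v$ be a map from $[M]^n$ to a real Hilbert space such that $\|v(I)-v(I')\|\leqslant\varepsilon$ for all neighbours $I,I'$. Then there are tuples $I_-<I<I_+$ such that both $\|v(I_-)-v(I)\|$ and $\|v(I_+)-v(I)\|$ are at most $3\varepsilon\sqrt n$.
\end{lem}

\begin{proof}
By rescaling we may take $\varepsilon=1$. Suppose that there is a counterexample for every $M$, and translate it so that it vanishes at $(1,\dots,n)$. Any tuple is reached from $(1,\dots,n)$ by changing the coordinates one at a time, starting with the last. So all the counterexamples are bounded by $n$.

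Pass to a subsequence along which the inner product of the values at any two fixed tuples converges. The limit is positive semidefinite. Hence it is the Gram matrix of a bounded map $v$ from the set of all increasing $n$--tuples of positive integers to a Hilbert space. This map satisfies $\|v(I)-v(I')\|\leqslant1$ for neighbours, and
\begin{equation}\label{eq:counter}
\max_\pm\|v(I_\pm)-v(I)\|\geqslant3\sqrt n\qquad\text{whenever }I_-<I<I_+.
\end{equation}

Fix a non-principal ultrafilter on the positive integers. Put $v_n=v$. For $p=n,\dots,1$ let $v_{p-1}(i_1,\dots,i_{p-1})$ be the weak limit of $v_p(i_1,\dots,i_{p-1},i)$ as $i$ runs along the ultrafilter. In particular $v_0$ is a single vector. The norm is weakly lower semicontinuous, so the values of each $v_p$ at neighbours are at distance at most $1$. For the same reason the vectors
\[
v_p(i_1,\dots,i_{p-1},i)-v_{p-1}(i_1,\dots,i_{p-1})
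\]
have norm at most $1$. They tend weakly to $0$ along the ultrafilter. Thus, given $i_1<\dots<i_{p-1}$, there are arbitrarily large $i_p$ with
\[
\|v_p(i_1,\dots,i_p)-v_0\|^2\leqslant\|v_{p-1}(i_1,\dots,i_{p-1})-v_0\|^2+2.
\]
It follows that there are tuples $I$ with arbitrarily large first entry such that $\|v(I)-v_0\|\leqslant\sqrt{2n}$. Three such tuples $I_-<I<I_+$ contradict \eqref{eq:counter}, since $2\sqrt2<3$.
\end{proof}

\begin{prop}\label{prop:lower}
There are constants $M$ and $r_0\geqslant4A^2$, depending only on $A$, $\delta$ and $C$, such that the following holds. Let $r\geqslant r_0$, and let $f\neq0$ be a symmetric kernel of propagation at most $r$. Then there are an integer $1\leqslant k\leqslant M$, an origin map $b\colon V^{k+1}\to V$ and a point $z\in V$ such that, for $t=r/(4A)$,
\[
\|T_{b,z,t}\|\geqslant\frac\delta4\Big(\frac\delta2\|f\|\Big)^k.
\]
\end{prop}

\begin{proof}
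Fix $n=2^j$ with $72A^3/\sqrt n\leqslant\delta/4$. Let $M$ be given by Lemma~\ref{lem:hamming} for this $n$, and put $r_0=\max\{4A^2,njC\}$. Let $r$ and $f$ be as in the statement. Put $s=r/(4A^2)$, so that $s\geqslant1$ and $t=As$.\medskip

\emph{Step 1: a Markov chain.} Take $U$ from Lemma~\ref{lem:local}, and put $\theta=\|f_U\|\geqslant\frac\delta2\|f\|$. The finite matrix $f_U$ is symmetric and non-negative. Hence there is a non-negative unit vector $\psi\in\ell^2(U)$ with $f_U\psi=\theta\psi$. Consider the Markov chain $(y_1,\dots,y_M)$ on the support of $\psi$, with initial distribution $\psi^2$ and with transition probabilities $f(x,y)\psi(y)/(\theta\psi(x))$. Since $f$ is symmetric, the chain is stationary. For $\omega\in U^{k+1}$ we have
\begin{equation}\label{eq:law}
\Prob\big((y_i,\dots,y_{i+k})=\omega\big)=\theta^{-k}\,\psi(\omega_0)\,w(\omega)\,\psi(\omega_k).
\end{equation}
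For $I=(i_1,\dots,i_n)\in[M]^n$ consider the random point $p_I=\mu_j(y_{i_1},\dots,y_{i_n})$. If $I$ and $I'$ are neighbours, then \eqref{eq:iterated} and the choice of $r_0$ give
\begin{equation}\label{eq:neighbours}
d(p_I,p_{I'})\leqslant\frac{2Ar}n+jC\leqslant\frac{3Ar}n.
\end{equation}

\emph{Step 2: a map to a Hilbert space.} Let $\pi$ be an $(A,\delta)$--rounding at scale $s$, independent of the chain. For $z,p\in V$ put
\[
\Theta_{\pi,z}(p)=\min\big\{1,\ s^{-1}d\big(p,V\setminus\pi^{-1}(z)\big)\big\},
\]
where the distance to the empty set is infinite. The function $\Theta_{\pi,z}$ is $s^{-1}$--Lipschitz, and it vanishes outside $\pi^{-1}(z)\subset B(z,t)$. For given $\pi$ and $p$ the number $\Theta_{\pi,z}(p)$ can be non-zero only for $z=\pi(p)$. For this $z$ it equals $1$ if $\pi$ is constant on $B(p,s)$.

Let $\mathcal H$ be the $L^2$--space of real functions of the chain, of $\pi$ and of $z\in V$, where $V$ carries the counting measure. We write $\int$ for the corresponding integral. Define $v(I)\in\mathcal H$ by $v(I)=\Theta_{\pi,z}(p_I)$. By the preceding remarks,
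\[
0\leqslant v(I)\leqslant1,\qquad\|v(I)\|\leqslant1,\qquad\int v(I)^3\geqslant\delta.
\]
Let $I,I'$ be neighbours. For fixed values of the chain and of $\pi$, the functions $v(I)$ and $v(I')$ differ for at most two values of $z$. So \eqref{eq:neighbours} gives
\[
\|v(I)-v(I')\|\leqslant\frac2s\cdot\frac{3Ar}n=\frac{24A^3}n.
\]
By Lemma~\ref{lem:hamming} and the choice of $n$, there are $I_-<I<I_+$ with $\|v(I_\pm)-v(I)\|\leqslant\delta/4$. Pointwise we have
\[
\big|v(I_-)v(I)v(I_+)-v(I)^3\big|\leqslant v(I)\,|v(I_-)-v(I)|+v(I)\,|v(I_+)-v(I)|.
\]
Therefore, by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:triple}
\int v(I_-)\,v(I)\,v(I_+)\geqslant\delta-2\cdot\frac\delta4=\frac\delta2.
\end{equation}

\emph{Step 3: the Markov property.} Write $I=(i_1,\dots,i_n)$ and put $k=i_n-i_1$. Then $1\leqslant k\leqslant M$. Define an origin map by
\[
b(\omega)=\mu_j(\omega_{0},\omega_{i_2-i_1},\dots,\omega_{i_n-i_1}),
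\]
so that $p_I=b(y_{i_1},y_{i_1+1},\dots,y_{i_n})$. Put $N=\sup_z\|T_{b,z,t}\|\leqslant\|f\|^k$.

Fix $\pi$ and $z$, and let $\Ex$ denote expectation over the chain only. For $x$ in the support of $\psi$ put
\[
\alpha_-(x)=\Ex\big(v(I_-)\mid y_{i_1}=x\big),\qquad\alpha_+(x)=\Ex\big(v(I_+)\mid y_{i_n}=x\big),
\]
and extend these functions by zero. Each $y_i$ has distribution $\psi^2$, so Jensen's inequality gives $\|\psi\alpha_\pm\|^2\leqslant\Ex\,v(I_\pm)^2$.

The variable $v(I_-)$ depends only on times before $i_1$, and $v(I_+)$ only on times after $i_n$. Given $(y_{i_1},y_{i_1+1},\dots,y_{i_n})=\omega$, they are therefore independent, with expectations $\alpha_-(\omega_0)$ and $\alpha_+(\omega_k)$. Using \eqref{eq:law} and the bound $\Theta_{\pi,z}\leqslant\mathbf 1_{B(z,t)}$, we obtain
\begin{align*}
\Ex\big(v(I_-)v(I)v(I_+)\big)&=\theta^{-k}\sum_{\omega\in U^{k+1}}(\psi\alpha_-)(\omega_0)\,w(\omega)\,\Theta_{\pi,z}(b(\omega))\,(\psi\alpha_+)(\omega_k)\\
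&\leqslant\theta^{-k}\sum_{x,y}(\psi\alpha_-)(x)\,T_{b,z,t}(x,y)\,(\psi\alpha_+)(y)\\
&\leqslant\theta^{-k}N\,\big(\Ex\,v(I_-)^2\big)^{1/2}\big(\Ex\,v(I_+)^2\big)^{1/2}.
\end{align*}
Now sum over $z$ and integrate over $\pi$. By \eqref{eq:triple} and the Cauchy--Schwarz inequality,
\[
\frac\delta2\leqslant\theta^{-k}N\,\|v(I_-)\|\,\|v(I_+)\|\leqslant\theta^{-k}N.
\]
Hence $\|T_{b,z,t}\|\geqslant\frac\delta4\theta^k$ for some $z$, as required.
\end{proof}

The two estimates together give the criterion.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Take $M$ and $r_0$ from Proposition~\ref{prop:lower}. Let $r\geqslant r_0$, and let $f\neq0$ be a symmetric kernel of propagation at most $r$. For $t=r/(4A)$ we have $t\geqslant1$ and $2At=r/2$. By Propositions~\ref{prop:lower} and~\ref{prop:upper} and by \eqref{eq:powers}, for some $1\leqslant k\leqslant M$ and some $b$ and $z$,
\[
\frac\delta4\Big(\frac\delta2\Big)^k\|f\|^k\leqslant\|T_{b,z,t}\|\leqslant\delta^{-2}K(r/2)\,\|f\|^{k-1}\|f\|_2.
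\]
Thus $\|f\|\leqslant4\delta^{-3}(2/\delta)^MK(r/2)\|f\|_2$.

An arbitrary kernel $f$ is bounded entrywise by the sum of $f$ and its transpose. This sum is a symmetric kernel with the same propagation, and its $2$--norm is at most $2\|f\|_2$. So the first assertion holds with $\Lambda=8\delta^{-3}(2/\delta)^M$. Iterating it, for $r\geqslant r_0$ we get
\[
K(r)\leqslant\Lambda\,K(r_0)\,(r/r_0)^{\log_2\Lambda},
\]
and $K(r_0)$ is finite by \eqref{eq:Kfinite}.
\end{proof}

\section{Rapid decay for systolic groups}\label{sec:main}

\subsection{Actions on systolic complexes}

We now combine Sections~\ref{sec:tree} and~\ref{sec:traj}. It remains to make the action free and to produce a coarse mean.

\begin{tw}\label{mainthm}
Let $G$ act on a uniformly locally finite systolic complex $X$, with vertex stabilisers of uniformly bounded order. Then for any vertex $v$ the group $G$ has RD with respect to $g\mapsto d(v,gv)$. If $G$ is finitely generated, then $G$ has RD. In particular, every systolic group has RD.
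\end{tw}

\begin{proof}
Let $D_0$ be a set of representatives of the $G$--orbits in $X^{(0)}$. Put $V=G\times D_0$, with $G$ acting on the first factor by left multiplication. This action is free. The map $\rho\colon V\to X^{(0)}$ given by $\rho(g,u)=gu$ is equivariant and onto, and the sizes of its fibres are the orders of vertex stabilisers. Equip $V$ with the pseudometric $d(x,y)=d(\rho(x),\rho(y))$. By our assumptions $V$ has bounded geometry.

Choose any section $\iota$ of $\rho$. If $\pi$ is an $(A,\frac12)$--rounding of $X^{(0)}$ at scale $s$, then $\iota\circ\pi\circ\rho$ is an $(A,\frac12)$--rounding of $V$ at scale $s$. So $V$ admits linear roundings by Proposition~\ref{prop:rounding}.

For one pair $(x,y)$ in each $G$--orbit in $V\times V$, choose $\mu(x,y)\in V$ such that $\rho(\mu(x,y))$ is a vertex of the simplex $\tau(\rho(x),\rho(y))$ from Section~\ref{sec:systolic}. As the action on $V\times V$ is free, this extends to an equivariant map $\mu$. Since $\tau$ is equivariant, the same condition then holds for all pairs.

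We check that $\mu$ is a coarse mean. Let $x,y,x',y'$ now be vertices of $X$. The simplices $\tau(x,y)$ and $\tau(y,x)$ are equal or consecutive terms of one Euclidean geodesic. Hence any vertex of the first is within distance $2$ of any vertex of the second. Pick arbitrary vertices in the five simplices
\[
\tau(x,y),\quad\tau(x,y'),\quad\tau(y',x),\quad\tau(y',x'),\quad\tau(x',y').
\]
By this remark and Theorem~\ref{thm:euclid}, the consecutive distances are at most $\frac12d(y,y')+C_0$, $2$, $\frac12d(x,x')+C_0$ and $2$. Thus $\mu$ is a coarse mean with $C=2C_0+4$.

The first two assertions follow from Theorem~\ref{thm:criterion} and Lemma~\ref{lem:kernelsRD}. For a proper and cocompact action the complex is uniformly locally finite, the stabilisers have bounded order, and the group is finitely generated. This gives the last assertion.
\end{proof}

\subsection{Groups of finite Assouad--Nagata dimension}

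A finitely generated group has \emph{finite Assouad--Nagata dimension} if there are constants $N$ and $C_1$ with the following property. For every $s\geqslant1$ the group can be covered by sets of diameter at most $C_1s$, in the word metric, so that each ball of radius $s$ meets at most $N$ of them. This condition is invariant under quasi-isometries.

\begin{cor}\label{cor:cat0}
Let $G$ act properly and cocompactly by isometries on a proper $\mathrm{CAT}(0)$ space $Y$. If $G$ has finite Assouad--Nagata dimension, then $G$ has RD.
\end{cor}

\begin{proof}
Fix $y_0\in Y$ and let $V=G$ with $d(g,h)=d_Y(gy_0,hy_0)$. This space has bounded geometry and is quasi-isometric to $G$ with a word metric. Choose $R$ such that every point of $Y$ is within $R$ of $Gy_0$. For each $g$ choose $\mu(1,g)\in G$ such that $\mu(1,g)y_0$ is within $R$ of the midpoint of $[y_0,gy_0]$, and put $\mu(g,h)=g\,\mu(1,g^{-1}h)$. By convexity of the $\mathrm{CAT}(0)$ metric, $\mu$ is a coarse mean with $C=2R$.

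There are $N$ and $C_2$ such that for every $s\geqslant1$ the space $V$ has a countable cover $\mathcal U$ by non-empty sets of diameter at most $C_2s$, in which each ball of radius $2s$ meets at most $N$ members. Choose a point $x_U$ in each $U\in\mathcal U$, and give the members of $\mathcal U$ independent uniform labels in $[0,1]$. Put $\pi(x)=x_U$, where $U$ has the least label among the members meeting $B(x,s)$. Then $d(x,\pi(x))\leqslant(C_2+1)s$.

With probability at least $1/N$, the least label among the members meeting $B(x,2s)$ belongs to a member $U$ which contains $x$. In this case $\pi(y)=x_U$ for all $y\in B(x,s)$. Thus $V$ admits linear roundings, and we conclude by Theorem~\ref{thm:criterion} and Lemma~\ref{lem:kernelsRD}.
\end{proof}

\section{Examples}\label{sec:ex}

We finish with some classes of groups covered by our results, and with an example showing that a hypothesis of Theorem~\ref{mainthm} is needed.

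\subsection{Small cancellation groups}

For graphical complexes and graphical presentations we refer to \cite[Sections 6--8]{OPry}. A classical presentation is the special case in which every relator graph is a cycle.

\begin{cor}\label{cor:c6}
A group acting properly and cocompactly on a simply connected $C(6)$ graphical complex has RD. In particular, every group with a finite classical or graphical $C(6)$ presentation has RD.
\end{cor}

\begin{proof}
A group with such an action is systolic by \cite[Theorem F]{OPry}, so Theorem~\ref{mainthm} applies. A finite $C(6)$ presentation gives such an action by \cite[Section 8.1]{OPry}.
\end{proof}

Finite $C(7)$ and $C'(\frac16)$ presentations define hyperbolic groups, so the corollary is of interest for $C(6)$ groups which are not hyperbolic. It says nothing about infinite presentations; for these see \cite{AD}.

\subsection{Systolic groups of higher dimension}

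Fundamental groups of finite locally $6$--large simplices of finite groups act properly and cocompactly on systolic complexes \cite[Section 6]{JS}. By Theorem~\ref{mainthm} all of them have RD. One example is the non-hyperbolic group of \cite[Section 8.4]{OPry}, which acts on a $3$--dimensional systolic pseudomanifold carrying no invariant $\mathrm{CAT}(0)$ metric.

\subsection{Buildings}

The Davis realisation of a building of any finite-rank Coxeter type is $\mathrm{CAT}(0)$ \cite{Dav}. Such a building has finite asymptotic Assouad--Nagata dimension by \cite[Appendix]{BCGOb}, which is based on \cite{DySc}. Hence Corollary~\ref{cor:cat0} applies to every group acting properly and cocompactly on a locally finite building of finite rank.

\subsection{Unbounded stabilisers}\label{sec:sharp}

The finitely generated group $G=\mathrm{SL}_3(\mathbb F_2[t])$ is a lattice in $\mathrm{SL}_3(\mathbb F_2(\!(t^{-1})\!))$. It therefore acts properly on a uniformly locally finite $\widetilde A_2$--building, which is a systolic complex. Let $a\in\mathrm{SL}_2(\mathbb F_2[t])$ be the matrix with rows $(t,1)$ and $(1,0)$. Then $a+a^{-1}=t$, and $\mathbb F_2[t]^2$ is a free module of rank one over $\mathbb F_2[a^{\pm1}]$. So the subgroup $\mathbb F_2[t]^2\rtimes\langle a\rangle$ of $G$ is the lamplighter group. It is amenable and has exponential growth, and hence $G$ does not have RD \cite{Jol}. Thus the bound on the orders of stabilisers cannot be omitted from Theorem~\ref{mainthm}.

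\end{document}
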